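\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hm}{\mathcal{H}}
\newcommand{\Leb}{\mathcal{L}}
\newcommand{\e}{\epsilon}
\newcommand{\MCP}{\mathrm{MCP}}
\newcommand{\CD}{\mathrm{CD}}

\begin{document}

\title{Rectifiability under Synthetic Lower Curvature Bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every non-collapsed metric measure space with the measure
contraction property $\MCP(K,N)$ is rectifiable, and that its tangent cone
at almost every point is unique and is an $N$-dimensional normed space. In
particular, this holds for non-collapsed $\CD(K,N)$ spaces. Nothing is
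assumed about tangent cones or about the branching of geodesics. The sharp
Bishop inequality follows. By the same method, we show that every Busemann
concave space of finite Hausdorff dimension has integer dimension, carries a
nontrivial Hausdorff measure and is rectifiable. We end with the Heisenberg
group, which shows the role of the non-collapsing hypothesis.
\end{abstract}

\maketitle

\section{Introduction}

Let $(X,d)$ be a metric space and let $m$ be a Borel measure on it. The
space is called $N$-rectifiable if $m$-almost all of it is covered by
countably many Lipschitz images of subsets of $\R^N$. The
curvature-dimension condition $\CD(K,N)$ of \cite{LoVi,St} and the weaker
measure contraction property $\MCP(K,N)$ of \cite{Oh,St} express, through
optimal transportation, that the Ricci curvature is at least $K$ and the
dimension is at most $N$. It is a long-standing problem to decide which of
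these spaces are rectifiable. For $\MCP(K,N)$ some hypothesis is necessary,
since the Heisenberg group satisfies $\MCP(0,5)$ \cite{Ju}. We call the
space \emph{non-collapsed} if $m$ is absolutely continuous with respect to
the Hausdorff measure $\Hm^N$. This includes the case $m=\Hm^N$.

Cheeger and Colding \cite{ChCo} proved that limits of Riemannian manifolds
with a lower Ricci bound are rectifiable. Mondino and Naber \cite{MoNa}
extended this to $\mathrm{RCD}(K,N)$ spaces, and De Philippis and Gigli
\cite{DeGi} developed the non-collapsed $\mathrm{RCD}$ theory. These works
rely on the splitting theorem, which fails for general $\CD$ and $\MCP$
spaces. In 2025, Magnabosco, Mondino and Rossi \cite{MaMoRo} proved that a
non-collapsed $\MCP(K,N)$ space is rectifiable \emph{provided that its
tangent cone is unique at almost every point}. Under that assumption the
tangents are Carnot groups \cite{LD}. They exclude the nonabelian ones and
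conclude by a theorem of Bate \cite{Ba}. They also treat pointwise Ahlfors
regular $\CD(K,N)$ spaces with unique tangents in dimension less than five,
and the obstruction needed in higher dimensions has just been obtained in
\cite{SF}. This approach cannot start without uniqueness of tangents.

In this paper, we prove rectifiability of all non-collapsed $\MCP(K,N)$
spaces. Uniqueness of tangents becomes a conclusion.

One step of the method resembles the work of Agrachev and Lee \cite{AgLe} on
transportation under nonholonomic constraints, which builds on McCann
\cite{Mc}. They do not try to describe all minimizers. They use that a
Lipschitz potential is differentiable at almost every starting point, and
that its differential there is a covector for which the minimizer satisfies
the maximum principle. We differentiate the potentials $d(\cdot,z)$, with
Cheeger's differentiability theorem \cite{Ch} in place of Rademacher's. A
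Cheeger chart records only the horizontal part of a displacement, so the
space might carry a hidden nonholonomic constraint. The maximum principle
shows that, for almost every pair $(x,z)$, the chart records the full length
of short initial pieces of all geodesics from $x$ to $z$. In a non-collapsed
space these pieces fill almost all of a small ball about $x$. So there is no
constraint, and the chart is bi-Lipschitz on large sets.

The same idea applies to Busemann concave spaces, which are the Finsler
counterpart of Alexandrov spaces of nonnegative curvature \cite{BuGrPe}.
Kell \cite{Ke} proved that they satisfy the measure contraction property if
their Hausdorff measure is nontrivial. Han and Yin \cite{HaYi} obtained
nontriviality, integer dimension and rectifiability under two more
hypotheses, $S$-concavity and local semi-convexity of the squared distance.
We need only that the Hausdorff dimension is finite.

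Sections 2 and 3 collect what we use about measure contraction and about
differentiation on metric spaces.

In section 4, we prove the rectifiability theorem (Theorem \ref{main}). It
describes the $N$-dimensional part of an arbitrary $\MCP(K,N)$ space.
Rectifiability of collapsed $\CD(K,N)$ spaces is not settled here.

In section 5, we deduce the Bishop inequality (Corollary \ref{bishop}) and
a gap for the Hausdorff dimension when $N$ is not an integer (Corollary
\ref{gap}).

In section 6, we treat Busemann concave spaces, and more generally spaces
which are concave up to a constant factor (Theorem \ref{busemann}).

Section 7 discusses the Heisenberg group. Two standard facts are proved in
the appendix.

\section{The Measure Contraction Property}

Throughout, $(X,d)$ is a complete separable geodesic space with more than
one point, and $m$ is a Borel measure which is positive and finite on every
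ball. Balls $B(x,r)$ are open. A geodesic is a minimizing curve
$\gamma:[0,1]\to X$ of constant speed, unless we say that it has unit speed.
Its length is $\ell(\gamma)$, and $e_t(\gamma)=\gamma_t$. We put
$\omega_N=\pi^{N/2}/\Gamma(1+N/2)$ and normalize $\Hm^N$ in the usual way.
In a $k$-dimensional normed space, $\Hm^k$ is the multiple of the Lebesgue
measure $\Leb^k$ which gives mass $\omega_k$ to the unit ball (see
\cite{Ki}).

For $N>1$, let $a=\sqrt{|K|/(N-1)}$. Let $s_K(r)$ be $\sin ar$, $r$ or
$\sinh ar$ according as $K$ is positive, zero or negative.

\begin{defn}[\cite{Oh}]
The space satisfies $\MCP(K,N)$ if the following holds. For every $x\in X$
and every Borel set $A$ with $0<m(A)<\infty$, contained in $B(x,\pi/a)$ when
$K>0$, there is a measure $\eta$ on the geodesics starting at $x$ such that
$(e_1)_*\eta=m|_A$ and
\[
(e_t)_*\left(t\,\Big(\frac{s_K(t\ell)}{s_K(\ell)}\Big)^{N-1}\eta\right)
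\le m,\qquad 0<t\le1 .
\]
When $K=0$ the weight is $t^N$, and we also allow $N=1$.
\end{defn}

The condition $\CD(K,N)$ implies $\MCP(K,N)$ \cite{Ra}, and $\MCP(K,N)$
implies $\MCP(K',N)$ for $K'\le K$ \cite{Oh}. Our main theorem uses only the
following consequence.

\begin{defn}
Let $N\ge1$ and let $\kappa:(0,\infty)\to(0,1]$ be non-increasing. The
measure $m$ is \emph{$(N,\kappa)$-contracting} if, for all $x\in X$ and
$R>0$, there is a measure $\eta$ on the geodesics starting at $x$ with
\begin{equation}\label{contract}
(e_1)_*\eta=m|_{B(x,R)},\qquad \kappa(R)\,t^N\,(e_t)_*\eta\le m
\quad\text{for }0<t\le1 .
\end{equation}
It is \emph{contracting} if this holds for some $N$ and $\kappa$.
\end{defn}

Under $\MCP(K,N)$ we can take $\kappa=1$ if $K\ge0$, and
$\kappa(R)=(aR/\sinh aR)^{N-1}$ if $K<0$. In both cases $\kappa(0+)=1$.

Evaluating (\ref{contract}) on $B(x,tR)$ gives
\begin{equation}\label{doubling}
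m(B(x,r))\ge\kappa(R)\,(r/R)^N\,m(B(x,R)),\qquad 0<r\le R .
\end{equation}
So a contracting measure is doubling at bounded scales. In particular, closed
balls are compact and the Lebesgue density theorem holds.

\begin{lem}\label{basic}
Let $m$ be $(N,\kappa)$-contracting.
\begin{enumerate}
\item If a Borel set $A$ has $m$-density one at $x$, then
$d(y,A)=o(d(x,y))$ as $y\to x$.
\item If $\kappa(0+)=1$, then the limit
\[
\theta(x)=\lim_{r\to0}\frac{m(B(x,r))}{\omega_Nr^N}\in(0,\infty]
\]
exists at every point. Moreover $\Hm^N\ll m$, and the Borel set
$X_N=\{\theta<\infty\}$ satisfies $\Hm^N(X\setminus X_N)=0$.
\end{enumerate}
\end{lem}

The proof is in the appendix.

\section{Differentiation of Lipschitz Functions}

A Borel function $g\ge0$ is an upper gradient of $u$ if its integral along
every rectifiable curve bounds the difference of the values of $u$ at the
endpoints. We write $u_B$ for the mean of $u$ on $B$. For $\MCP$ spaces, a
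Poincar\'e inequality with a large exponent is due to Eriksson-Bique
\cite{Er}. The version below is proved in the appendix.

\begin{prop}\label{poincare}
Let $m$ be $(N,\kappa)$-contracting, let $p>N$ and let $R>0$. There is a
constant $C$ such that, for every ball $B=B(x_0,r)$ with $r\le R$ and every
locally integrable Borel function $u$ with upper gradient $g$,
\[
\frac1{m(B)}\int_B|u-u_B|\,dm\le
Cr\left(\frac1{m(3B)}\int_{3B}g^p\,dm\right)^{1/p}.
\]
\end{prop}

Hence the next theorem applies to every contracting measure. Its first part
is due to Cheeger \cite{Ch}, and its second part to De Philippis, Marchese
and Rindler \cite{DeMaRi}.

\begin{thm}\label{cheeger}
Suppose that $m$ is doubling and satisfies a Poincar\'e inequality as above,
with constants uniform on balls of bounded radius. Then $m$-almost all of
$X$ is covered by countably many Borel sets $U$ of positive measure, each
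equipped with a Lipschitz map $\phi:X\to\R^k$, where $k$ depends on $U$,
such that the following hold.
\begin{enumerate}
\item For every Lipschitz $f:X\to\R$ and $m$-almost every $x\in U$, there
is a unique covector $Df(x)\in\R^{k*}$ with
\[
f(y)-f(x)=Df(x)\big(\phi(y)-\phi(x)\big)+o(d(x,y))\quad\text{as }y\to x .
\]
\item $\phi_*(m|_U)\ll\Leb^k$.
\end{enumerate}
\end{thm}

The pair $(U,\phi)$ is a chart of dimension $k$. We have $k\ge1$, as one
sees by applying (1) to a distance function. For $\xi\in\R^{k*}$, put
\[
|\xi|_x=\limsup_{y\to x}\frac{|\xi(\phi(y)-\phi(x))|}{d(x,y)} .
\]
This seminorm is a Borel function of $x$. Uniqueness of the differential of
$f=0$ shows that it is a norm for almost every $x\in U$. We remove a null
set from $U$ so that it is a norm at every point, and denote the dual norm
on $\R^k$ by $\|\cdot\|_x$.

Any limit point $v$ of $(\phi(y)-\phi(x))/d(x,y)$ as $y\to x$ satisfies
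$\xi(v)\le|\xi|_x$ for all $\xi$. Therefore
\begin{equation}\label{upper}
\limsup_{y\to x}\frac{\|\phi(y)-\phi(x)\|_x}{d(x,y)}\le1 .
\end{equation}

\begin{defn}
A point $x\in U$ is \emph{holonomic} if
\[
\lim_{y\to x}\frac{\|\phi(y)-\phi(x)\|_x}{d(x,y)}=1 .
\]
\end{defn}

\section{Rectifiability of Non-Collapsed Spaces}

Recall the density $\theta$ and the set $X_N$ from Lemma \ref{basic}.

\begin{thm}\label{main}
Let $m$ be $(N,\kappa)$-contracting with $\kappa(0+)=1$. For instance, let
$(X,d,m)$ satisfy $\MCP(K,N)$ or $\CD(K,N)$. If $N$ is not an integer, then
$m(X_N)=\Hm^N(X)=0$. If $N$ is an integer, then the following hold.
\begin{enumerate}
\item For every $\e>0$, there are countably many compact sets which cover
$m$-almost all of $X_N$ and $\Hm^N$-almost all of $X$, each of which is
$(1+\e)$-bi-Lipschitz to a subset of an $N$-dimensional normed space.
\item $m=\theta\,\Hm^N$ on $X_N$.
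\item For $m$-almost every $x\in X_N$, there is a norm $\|\cdot\|_x$ on
$\R^N$ such that
\[
(X,\ d/r,\ r^{-N}m,\ x)\longrightarrow
(\R^N,\ \|\cdot\|_x,\ \theta(x)\Hm^N,\ 0)\quad\text{as }r\to0
\]
in the pointed measured Gromov--Hausdorff sense.
\end{enumerate}
In particular, if $m\ll\Hm^N$, then $N$ is an integer, $X$ is
$N$-rectifiable, and its tangent cone is unique and normed at $m$-almost
every point.
\end{thm}

\begin{rem}
Bate and Li \cite{BaLi} prove rectifiability when the measure has positive
and finite densities in the dimension of the chart. Here the dimension of
the charts is not known in advance. That it equals $N$ on $X_N$ is part of
what we prove.
\end{rem}

The proof has three steps: a maximum principle, a volume count which shows
that almost all points of $X_N$ are holonomic, and a description of the
space at holonomic points. Fix a chart $(U,\phi)$ of dimension $k$. For
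$x\in U$, $z\in X$ and $r>0$, define
\[
E(x,z,r)=\inf_{\xi}\ \sup_{0<d(x,y)<r}
\frac{|d(y,z)-d(x,z)-\xi(\phi(y)-\phi(x))|}{d(x,y)},
\]
where $\xi$ runs over the covectors with rational coordinates. Each supremum
is lower semicontinuous in $(x,z)$, so $E(\cdot,\cdot,r)$ is Borel. It is
non-decreasing in $r$. If $d(\cdot,z)$ is differentiable at $x$, then
$E(x,z,0+)=0$, since $\phi$ is Lipschitz and rational covectors are dense.
Define also the closed set
\[
G(x,\e)=\{y\in X:\ \|\phi(y)-\phi(x)\|_x\ge(1-2\e)\,d(x,y)\}.
\]

\begin{lem}[Maximum principle]\label{pmp}
Let $0<\e<1/2$ and suppose that $E(x,z,r)<\e$. Then every point $y\in
B(x,r)$ which lies on a geodesic from $x$ to $z$ belongs to $G(x,\e)$.
\end{lem}

\begin{proof}
Choose $\xi$ for which the supremum is less than $\e$. Since $d(\cdot,z)$ is
$1$-Lipschitz, $|\xi|_x\le1+\e$. For $y$ as in the statement,
\begin{align*}
d(x,y)=d(x,z)-d(y,z)&\le-\xi(\phi(y)-\phi(x))+\e\,d(x,y)\\
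&\le(1+\e)\|\phi(y)-\phi(x)\|_x+\e\,d(x,y).
\end{align*}
It remains to note that $(1-\e)/(1+\e)\ge1-2\e$.
\end{proof}

\begin{rem}
Suppose that $f=d(\cdot,z)$ is differentiable at $x\neq z$, and put
$p=-Df(x)$. The computation shows that every initial velocity $v$, in the
chart, of a unit speed geodesic from $x$ to $z$ satisfies
$p(v)=1=\max\{p(w):\|w\|_x\le1\}$. These are the transversality and
maximality conditions used in \cite{AgLe}, at the initial time. We will not
need to propagate the covector along the geodesic.
\end{rem}

\begin{prop}\label{fill}
Under the hypotheses of Theorem \ref{main}, $m$-almost every point of $U\cap
X_N$ is holonomic.
\end{prop}

\begin{proof}
For each $z$, Theorem \ref{cheeger} gives $E(x,z,0+)=0$ for almost every
$x\in U$. By Fubini's theorem, almost every $x\in U$ has the property that
$E(x,z,0+)=0$ for almost every $z\in X$. Fix such a point $x$ with
$\theta(x)<\infty$. Fix $0<\e<1/2$ and write $G=G(x,\e)$.

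Let $R>0$ and let $\eta$ be as in (\ref{contract}). Put
\[
Z_t=\{z\in B(x,R):\ E(x,z,tR)<\e\}.
\]
Then $m(Z_t)\to m(B(x,R))$ as $t\to0$. If $\gamma$ starts at $x$ and
$\gamma_1\in Z_t$, then $\gamma_t\in G\cap B(x,tR)$ by Lemma \ref{pmp}.
Hence
\[
m\big(G\cap B(x,tR)\big)\ \ge\ \kappa(R)\,t^N\,
\eta\{\gamma:\gamma_1\in Z_t\}\ =\ \kappa(R)\,t^N\,m(Z_t).
\]
Letting $t\to0$ with $R$ fixed, we obtain
\begin{equation}\label{count}
\liminf_{r\to0}\frac{m(G\cap B(x,r))}{\omega_Nr^N}\ \ge\
\kappa(R)\,\frac{m(B(x,R))}{\omega_NR^N}.
\end{equation}
The left side does not depend on $R$, and the right side tends to
$\theta(x)$ as $R\to0$. Since $0<\theta(x)<\infty$, the set $G$ has density
one at $x$.

By Lemma \ref{basic}, every $y$ near $x$ is within $o(d(x,y))$ of a point of
$G$. As $\phi$ is Lipschitz, it follows that
\[
\liminf_{y\to x}\frac{\|\phi(y)-\phi(x)\|_x}{d(x,y)}\ge1-2\e .
\]
Let $\e\to0$ and use (\ref{upper}).
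\end{proof}

The last step is a routine blow-up argument, in the spirit of \cite{Ki}. It
does not require $\kappa(0+)=1$.

\begin{prop}\label{structure}
Let $m$ be contracting. Let $A\subset U$ be a Borel set almost all of whose
points are holonomic. Then the following hold.
\begin{enumerate}
\item Given $\lambda>1$, the set $A$ is, up to an $m$-null set, a countable
disjoint union of compact sets $P$ with the following property. There is a
norm $\|\cdot\|_P$, within a factor $\lambda$ of $\|\cdot\|_x$ for all $x\in
P$, such that $\phi:P\to(\R^k,\|\cdot\|_P)$ is $\lambda$-bi-Lipschitz.
\item At almost every $x\in A$, the limit
$\vartheta(x)=\lim_{r\to0}m(B(x,r))/(\omega_kr^k)$ exists and is positive
and finite. Moreover, the maps $\psi_r=(\phi-\phi(x))/r$ satisfy
\begin{equation}\label{distortion}
\lim_{r\to0}\ \sup_{y,y'\in B(x,Lr)}
\Big|\,\|\psi_r(y)-\psi_r(y')\|_x-\frac{d(y,y')}r\Big|=0
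\end{equation}
for every $L>0$, and $(X,d/r,r^{-k}m,x)$ converges to
$(\R^k,\|\cdot\|_x,\vartheta(x)\Hm^k,0)$.
\item After an $m$-null set is removed from $A$, we have
$m=\vartheta\,\Hm^k$ on $A$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Take a countable dense family of norms $\|\cdot\|_j$ on $\R^k$. Let
$A_{j,l}$ be the set of $x\in A$ such that $\|\cdot\|_j$ is within a factor
$\lambda$ of $\|\cdot\|_x$ and
\[
\lambda^{-1}d(x,y)\le\|\phi(y)-\phi(x)\|_j\le\lambda\,d(x,y)
\quad\text{for all }y\in B(x,1/l).
\]
The first condition is Borel and the second is closed. Every holonomic point
of $A$ lies in some $A_{j,l}$. Make these sets disjoint, cut each into
pieces of diameter less than $1/l$, and exhaust the pieces in measure by
disjoint compact sets.

(2) Fix such a decomposition for each $\lambda_i=1+1/i$. By Theorem
\ref{cheeger}, every piece $P$ satisfies $\phi_*(m|_P)=h_P\Leb^k$ for some
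integrable $h_P$ which vanishes off $\phi(P)$. There is a Borel set
$A'\subset A$ of full measure whose points $x$ are holonomic and have the
following properties for every $i$. The point $x$ belongs to a piece $P_i$
of the $i$-th decomposition, $P_i$ has density one at $x$, and $\phi(x)$ is
a Lebesgue point of $h_{P_i}$ with a positive finite value.

Let $x\in A'$, let $P$ be one of the $P_i$, and put $h=h_P(\phi(x))$. The
map $\phi|_P$ is bi-Lipschitz and $x$ is holonomic. So $\phi(P\cap B(x,Lr))$
lies between the intersections of $\phi(P)$ with two $\|\cdot\|_x$-balls of
center $\phi(x)$ and radii $(1\pm o(1))Lr$. Using the Lebesgue point
property and then the density of $P$, we obtain
\begin{equation}\label{measure}
r^{-k}(\psi_r)_*\big(m|_{B(x,Lr)}\big)\longrightarrow
h\,\Leb^k|_{\{\|v\|_x<L\}}
\end{equation}
in total variation. In particular, $\vartheta(x)$ exists and
\begin{equation}\label{density}
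\vartheta(x)=h_P(\phi(x))\,\Leb^k\{\|v\|_x<1\}/\omega_k .
\end{equation}
Thus the limit in (\ref{measure}) is $\vartheta(x)$ times the Hausdorff
measure of $\|\cdot\|_x$ on the ball of radius $L$. It also follows that
$\psi_r(B(x,Lr))$ is $o(1)$-dense in this ball.

By Lemma \ref{basic}, all points of $B(x,Lr)$ are within $o(r)$ of $P_i$. On
$P_i$, the map $\phi$ is $\lambda_i^2$-bi-Lipschitz for the norm
$\|\cdot\|_x$. So the upper limit in (\ref{distortion}) is at most
$2L(\lambda_i^2-1)$. Letting $i\to\infty$ proves (\ref{distortion}), and
with it the convergence of the rescaled spaces.

(3) Let $S\subset A'$ be a Borel set contained in a piece $P$ of the $i$-th
decomposition. Then $m(S)=\int_{\phi(S)}h_P\,d\Leb^k$. The unit balls of
$\|\cdot\|_x$ and $\|\cdot\|_P$ have volumes within a factor $\lambda_i^k$
of each other, and $\phi|_P$ changes $\Hm^k$ by at most the same factor. By
(\ref{density}), $m(S)$ is within a factor $\lambda_i^{2k}$ of
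$\int_S\vartheta\,d\Hm^k$. Summing over the pieces gives this for every
Borel set $S\subset A'$. Now let $i\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $(U,\phi)$ be a chart of dimension $k$ with $m(U\cap X_N)>0$. By
Proposition \ref{fill}, Proposition \ref{structure} applies to $A=U\cap
X_N$. At almost every point of $A$, both $\theta$ and $\vartheta$ are
positive and finite. Hence $k=N$ and $\vartheta=\theta$. In particular,
$m(X_N)=0$ if $N$ is not an integer.

By Lemma \ref{basic}, the set $X\setminus X_N$ and all $m$-null sets are
$\Hm^N$-null. So the assertions of the theorem follow from those of
Proposition \ref{structure}. If $m\ll\Hm^N$, then $m(X\setminus X_N)=0$,
which gives the last statement.
\end{proof}

\section{Applications: Volume and Dimension}

For an integer $N$, let $v_{K,N}(r)$ be the volume of a ball of radius $r$
in the simply connected $N$-dimensional space form of Ricci curvature $K$.
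The following inequality was proved for $\mathrm{RCD}$ spaces in
\cite{DeGi}.

\begin{cor}[Bishop inequality]\label{bishop}
If $(X,d,\Hm^N)$ satisfies $\MCP(K,N)$, then $N$ is an integer and
\[
\Hm^N(B(x,r))\le v_{K,N}(r)\quad\text{for all }x\in X,\ r>0 .
\]
\end{cor}

\begin{proof}
By Theorem \ref{main}, $N$ is an integer and $\theta=1$ almost everywhere.
The Bishop--Gromov theorem \cite{Oh} states that $m(B(x,r))/v_{K,N}(r)$ is
non-increasing in $r$. This proves the inequality on a dense set of $x$. It
extends to all $x$ because $x\mapsto m(B(x,r))$ is lower semicontinuous.
\end{proof}

The next statement has no non-collapsing hypothesis. The blow-up of
Hausdorff content in its proof is a standard device, used also in
\cite{DeGi}.

\begin{cor}\label{gap}
For every non-integer $N>1$, there is $\delta>0$ such that all $\MCP(K,N)$
spaces, with any $K$, have Hausdorff dimension at most $N-\delta$.
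\end{cor}

\begin{proof}
Suppose that $\dim_HX>s>0$. Then there are closed balls of arbitrarily small
radius $r$ all of whose countable covers satisfy
$\sum(\operatorname{diam}A_j)^s\ge r^s/2$. Otherwise, any cover by small
sets could be refined so as to halve this sum, and iteration would give
$\Hm^s(X)=0$.

If the corollary fails, there are $\MCP(K_i,N)$ spaces $X_i$ with
$\dim_HX_i>s_i$ and $s_i\to N$. Choose such a ball in $X_i$, with center
$x_i$, and rescale so that it has radius one and $m_i(B(x_i,1))=1$. If the
radii are small enough, the rescaled measures are
$(N,\kappa_i)$-contracting with $\kappa_i\to1$ locally uniformly. By
(\ref{doubling}) and Gromov's compactness theorem, a subsequence converges
to a pointed proper geodesic metric measure space $(Y,d,m,y)$.

The measure $m$ is $(N,1)$-contracting. Indeed, given a point of $Y$ and
$R>0$, take the measures in (\ref{contract}) for approximating points and
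radius $R+1$. Pass to a weak limit, and restrict it to geodesics of length
less than $R$.

Suppose that $\Hm^N(Y)=0$. Then the closed ball of radius $2$ about $y$ is
covered by finitely many open balls whose radii satisfy
$\sum(4\rho_j)^N<1/2$. For large $i$, balls of radii $2\rho_j$ cover the
closed unit ball about $x_i$, and $\sum(4\rho_j)^{s_i}<1/2$. This
contradicts the choice of that ball. So $\Hm^N(Y)>0$, and Theorem \ref{main}
implies that $N$ is an integer, contrary to the hypothesis.
\end{proof}

\section{Applications: Busemann Concave Spaces}

In this section no measure is given. Let $0<c\le1$. We say that a geodesic
space is \emph{concave with constant $c$} if
\begin{equation}\label{concave}
d(\gamma_t,\sigma_t)\ge c\,t\,d(\gamma_1,\sigma_1),\qquad 0\le t\le1,
\end{equation}
for all geodesics $\gamma,\sigma$ with $\gamma_0=\sigma_0$. The case $c=1$
is Busemann concavity \cite{Ke}. It includes Alexandrov spaces of
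nonnegative curvature and strictly convex normed spaces.

\begin{thm}\label{busemann}
Let $X$ be a complete geodesic space with more than one point which is
concave with constant $c$. Assume that $n=\dim_HX$ is finite. Then $n$ is an
integer and the following hold.
\begin{enumerate}
\item $0<\Hm^n(B(x,R))\le c^{-n}\omega_nR^n$ for all $x\in X$ and $R>0$.
\item $X$ is the image of a subset of an $n$-dimensional normed space under
a $c^{-1}$-Lipschitz map.
\item Statements {\rm(1)} and {\rm(3)} of Theorem \ref{main} hold with
$N=n$ and $m=\Hm^n$, and $\theta=1$ almost everywhere. In particular, the
tangent cone is unique and normed at $\Hm^n$-almost every point.
\item If $c=1$, then $(X,d,\Hm^n)$ satisfies $\MCP(0,n)$. If in addition
$\Hm^n(B(o,R))/(\omega_nR^n)\to1$ as $R\to\infty$ for some $o\in X$, then
$X$ is isometric to a normed space.
\end{enumerate}
\end{thm}

We do not know at the outset that $\Hm^n$ is nontrivial. So we first build
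an auxiliary contracting measure. The packing estimate below follows the
method used for quasi self-similar sets in \cite{Fa}. A set is
$\e$-separated if its distinct points are at distance at least $\e$. Note
that $n\ge1$, since $X$ contains a segment.

\begin{lem}\label{packing}
If $0<\e\le R$, then an $\e$-separated subset of a ball $B(o,R)$ has at most
$(20R/c\e)^n$ points. In particular, closed balls are compact.
\end{lem}

\begin{proof}
Let $S$ be such a subset with $M$ points, $2\le M<\infty$, and put
$\lambda=c\e/20R$. We define points $x_w$ indexed by finite words $w$ in the
alphabet $S$. Put $x_\emptyset=o$. If $w$ has length $j$ and $p\in S$, let
$x_{wp}$ be the point at time $\lambda^j$ on a geodesic from $x_w$ to $p$.
By induction, all these points lie in $B(o,2R)$ and $d(x_w,x_{wp})\le
3R\lambda^j$. So every infinite word defines a limit point in $X$.

For $p\ne q$, (\ref{concave}) gives $d(x_{wp},x_{wq})\ge c\e\lambda^j$. The
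descendants of $x_{wp}$ stay within $3R\lambda^{j+1}/(1-\lambda)\le
c\e\lambda^j/4$ of it. Therefore two infinite words whose longest common
prefix has length $j$ define points at distance at least $c\e\lambda^j/2$.
The set of limit points thus has a Lipschitz map onto $S^{\mathbb N}$ with
the metric $\lambda^j$. The latter space has Hausdorff dimension $\log
M/\log(1/\lambda)$, and this number is therefore at most $n$.
\end{proof}

\begin{lem}\label{existence}
The space $X$ carries a contracting measure.
\end{lem}

\begin{proof}
Let $S_\e$ be a maximal $\e$-separated subset of $X$ and let $\nu_\e$ be its
counting measure. Fix $x\in X$ and choose a geodesic $\gamma^p$ from $x$ to
each $p\in S_\e$. Let $q\in S_\e$ and $0<t\le1$. By (\ref{concave}), the
points $p$ with $\gamma^p_t\in B(q,\e)$ lie in a ball of radius $2\e/ct$. By
Lemma \ref{packing}, there are at most $Ct^{-n}$ of them, where
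$C=(40/c^2)^n$. The balls $B(q,\e)$ cover $X$. So for every function
$g\ge0$,
\begin{equation}\label{discrete}
\sum_{p\in S_\e}g(\gamma^p_t)\le Ct^{-n}\int g^\e\,d\nu_\e,\qquad
g^\e(q)=\sup_{B(q,\e)}g .
\end{equation}

Fix $o\in X$. Let $\e<1/2$ and $R\ge1$. Taking $x=o$, $t=1/2R$ and the
indicator of $B(o,1/2)$ for $g$, we get
\[
\nu_\e(B(o,R))\le C(2R)^n\,\nu_\e(B(o,1)).
\]
Hence, along a sequence $\e\to0$, the measures $\nu_\e/\nu_\e(B(o,1))$
converge against compactly supported continuous functions to a nonzero Radon
measure $m$.

Now fix $x$ and $R$. The measures
\[
\frac1{\nu_\e(B(o,1))}\sum_{p\in S_\e\cap B(x,R+1)}\delta_{\gamma^p}
\]
have bounded mass and are carried by a fixed compact set of geodesics. Let
$\bar\eta$ be a limit along a further subsequence. Then $(e_1)_*\bar\eta=m$
on $B(x,R+1)$. Applying (\ref{discrete}) to compactly supported continuous
$g$ gives $(e_t)_*\bar\eta\le Ct^{-n}m$ for every $t$. The restriction of
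$\bar\eta$ to geodesics of length less than $R$ satisfies (\ref{contract})
with $N=n$ and $\kappa=1/C$. Finally, (\ref{doubling}) with large $R$ shows
that $m$ is positive on every ball.
\end{proof}

The volume count of Proposition \ref{fill} is not available for this
measure. We replace it by a compactness property of the geodesics issuing
from a point.

\begin{lem}\label{directions}
If $m$ is any contracting measure on $X$, then almost every point of every
chart is holonomic.
\end{lem}

\begin{proof}
Let $Z$ be a countable dense subset of $X$. Almost every point $x$ of the
chart satisfies $E(x,z,0+)=0$ for all $z\in Z$. Fix such an $x$ and
$0<\e<1/2$. Consider the unit speed geodesics from $x$ to points of
$Z\setminus\{x\}$. Call two of them, $\gamma$ and $\sigma$, \emph{apart} if
$d(\gamma(r),\sigma(r))>\e r$ for some $r$ in their common domain. By
(\ref{concave}), we then have $d(\gamma(r),\sigma(r))>c\e r$ for all smaller
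$r>0$.

Given finitely many geodesics which are pairwise apart, their points at a
small time $r$ form a $c\e r$-separated subset of $B(x,2r)$. Lemma
\ref{packing} bounds their number. So there is a finite maximal family
$\sigma_1,\dots,\sigma_M$ of this kind. Let $r_0$ be the least of their
lengths.

Let $y\in Z$ with $0<d(x,y)<r_0$. A geodesic from $x$ to $y$ fails to be
apart from some $\sigma_j$. Hence
\[
\min_j\ d\big(y,\sigma_j(d(x,y))\big)\le\e\,d(x,y).
\]
By continuity, this holds for all $y\in B(x,r_0)$. By Lemma \ref{pmp}, the
points $\sigma_j(r)$ belong to $G(x,\e)$ for all $j$ and all small $r$. If
$L$ is the Lipschitz constant of $\phi$ for the norm $\|\cdot\|_x$, then
\[
\liminf_{y\to x}\frac{\|\phi(y)-\phi(x)\|_x}{d(x,y)}\ge1-2\e-L\e .
\]
Let $\e\to0$ and use (\ref{upper}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{busemann}]
Let $m$ be a contracting measure, which exists by Lemma \ref{existence}. Let
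$(U,\phi)$ be a chart of dimension $k$. By Lemma \ref{directions},
Proposition \ref{structure} applies to $A=U$. Its part (3) gives
$\Hm^k(X)>0$, so $k\le n$.

Let $x\in U$ satisfy (\ref{distortion}), and let $V=(\R^k,\|\cdot\|_x)$.
Choose a geodesic $\gamma^y$ from $x$ to each $y\in X$. For each $y$, the
vectors $\psi_t(\gamma^y_t)$ are bounded as $t\to0$. Let $\psi(y)$ be their
limit along a fixed ultrafilter converging to $t=0$. By (\ref{distortion})
and (\ref{concave}),
\[
\|\psi(y)\|_x=d(x,y),\qquad \|\psi(y)-\psi(y')\|_x\ge c\,d(y,y').
\]
So $\psi$ is injective, and its inverse $F:D\to X$, where $D=\psi(X)$, is
$c^{-1}$-Lipschitz. It maps the part of $D$ in the ball of radius $R$ about
$0$ onto $B(x,R)$. Consequently
\[
\Hm^k(B(x,R))\le c^{-k}\omega_kR^k .
\]
Thus $k=n$, and (2) holds. Since this applies to every chart, the displayed
inequality holds for a dense set of $x$. By lower semicontinuity, it holds
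for all $x$.

Next, let $x\in X$ be arbitrary. Since closed balls are compact, the
geodesics $\gamma^y$ from $x$ can be chosen to depend on $y$ in a Borel way.
By (\ref{concave}), every Borel set $S$ satisfies
\[
(ct)^n\,\Hm^n\{y:\gamma^y_t\in S\}\le\Hm^n(S).
\]
Taking $S=B(x,tR)$ with $R$ large shows that $\Hm^n$ is positive on every
ball. This completes (1). Pushing restrictions of $\Hm^n$ forward by
$y\mapsto\gamma^y$ shows that $\Hm^n$ is $(n,c^n)$-contracting. For $c=1$ it
gives $\MCP(0,n)$, as in \cite{Ke}. We may therefore repeat the argument
with $m=\Hm^n$. All charts have dimension $n$, and Proposition
\ref{structure} gives (3).

It remains to prove the rigidity statement in (4). The ratio
$\Hm^n(B(y,R))/(\omega_nR^n)$ is at most one and is non-increasing in $R$.
Its limit at infinity does not depend on $y$. So every ball of radius $R$
has measure $\omega_nR^n$. Take $x$, $V$ and the $1$-Lipschitz map $F:D\to
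X$ as above. If $O$ is an open subset of the ball of radius $R$ about $0$ in
$V$, then
\[
\omega_nR^n=\Hm^n(B(x,R))\le\Hm^n(F(D\cap O))+\omega_nR^n-\Hm^n(O).
\]
Hence $\Hm^n(F(D\cap O))\ge\Hm^n(O)$. In particular, $D$ is dense in $V$.

Let $v,w$ be distinct points of $D$, and put $r=\|v-w\|_x/2$. Take for $O$
the union of the two disjoint open balls of radius $r$ about $v$ and $w$. We
find that $B(F(v),r)\cup B(F(w),r)$ has measure at least $2\omega_nr^n$. So
these two open balls are disjoint. Since $X$ is geodesic, $d(F(v),F(w))\ge
2r$. Thus $F$ is an isometry. As $X$ is complete, $D$ is closed, and so
$D=V$.
\end{proof}

\section{Example: the Heisenberg Group}

Let $X=\R^3$ carry the subriemannian distance for which the vector fields
\[
\partial_{x_1}-\tfrac12x_2\,\partial_{x_3},\qquad
\partial_{x_2}+\tfrac12x_1\,\partial_{x_3}
\]
are orthonormal, and let $m$ be the Lebesgue measure. This space satisfies
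$\MCP(0,5)$ \cite{Ju}. The measure of a ball of radius $r$ is a constant
times $r^4$. By Pansu's theorem \cite{Pa}, the map $\phi=(x_1,x_2)$ is a
chart on the whole space, and the norms $\|\cdot\|_x$ are Euclidean.

The map $\phi$ is constant on vertical lines, so no point is holonomic.
Every tangent cone is the Heisenberg group itself. Lemma \ref{pmp} is still
valid, and so is (\ref{count}) with $N=5$. But now $\theta=\infty$. The
estimate accounts for a volume of order $r^5$ in a ball of volume of order
$r^4$, and the rest of the ball leaves room for the nonholonomic constraint.

Hence the hypothesis $m\ll\Hm^N$ in the last statement of Theorem \ref{main}
cannot be weakened to $m\ll\Hm^{N-1}$. We do not know whether $m\ll\Hm^s$
for some $s>N-1$ implies rectifiability. We also do not know whether the
density $\theta$ of a non-collapsed $\MCP(K,N)$ space must be constant
almost everywhere.

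\section{Appendix}

We give here the two proofs postponed in sections 2 and 3.

\begin{proof}[Proof of Lemma \ref{basic}]
(1) Let $0<\e<1$ and $r=d(x,y)$, and suppose that $B(y,\e r)$ does not meet
$A$. This ball lies in $B(x,2r)$, and $B(x,2r)\subset B(y,3r)$. By
(\ref{doubling}),
\[
m(B(x,2r)\setminus A)\ge m(B(y,\e r))\ge\kappa(3r)(\e/3)^Nm(B(x,2r)).
\]
This is impossible for small $r$ if $A$ has density one at $x$.

(2) By (\ref{doubling}), for every $R>0$,
\[
\liminf_{r\to0}r^{-N}m(B(x,r))\ge\kappa(R)R^{-N}m(B(x,R))>0 .
\]
Taking the upper limit as $R\to0$ shows that $\theta(x)$ exists. It is a
pointwise limit of lower semicontinuous functions, so it is Borel.

Suppose that $\theta>b>0$ on a bounded Borel set $S$. Let $O\supset S$ be
open and let $\delta>0$. Every point of $S$ is the center of a ball in $O$
of radius $r<\delta$ and measure at least $b\,\omega_Nr^N$. Choose a disjoint
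subfamily whose fivefold enlargements cover $S$. Letting $\delta\to0$ gives
$\Hm^N(S)\le5^Nm(O)/b$, and outer regularity gives
$\Hm^N(S)\le5^Nm(S)/b$. Since $\theta>0$ everywhere, we get $\Hm^N\ll m$.
Letting $b\to\infty$, we get $\Hm^N\{\theta=\infty\}=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{poincare}]
Let $x\in B$ and let $\eta$ be as in (\ref{contract}) for the ball
$B(x,2r)$. This ball contains $B$, and the geodesics charged by $\eta$ stay
in $3B$. By H\"older's inequality,
\begin{align*}
m(B)\,|u(x)-u_B|&\le\int|u(\gamma_0)-u(\gamma_1)|\,d\eta
\le2r\int_0^1\!\!\int g(\gamma_t)\,d\eta\,dt\\
&\le2r\,m(3B)^{1-1/p}\,\kappa(2R)^{-1/p}
\Big(\int_{3B}g^p\,dm\Big)^{1/p}\int_0^1t^{-N/p}\,dt .
\end{align*}
The last integral is finite because $p>N$. The ratio $m(3B)/m(B)$ is bounded
by (\ref{doubling}). Averaging over $x\in B$ completes the proof.
\end{proof}

\end{document}
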